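\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\en}{\operatorname{en}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Improved quasipolynomial bounds for the corners theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if $G$ is a finite abelian group and $A\subseteq G\times G$ contains no three points $(x,y)$, $(x+d,y)$, $(x,y+d)$ with $d\neq0$, then
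\[|A|\le |G|^2\exp\bigl(-c(\log|G|/\log\log|G|)^{1/15}\bigr).\]
The previous exponent, due to Jaber, Liu, Lovett, Ostuni and Sawhney, was $1/600$. Over $\mathbb F_2^n$ we raise their exponent $1/178$ to $1/12$. It follows that three-player \textsf{Exactly-N} has nondeterministic Number-on-Forehead complexity at least $(\log N)^{1/15-o(1)}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Szemer\'edi's theorem \cite{Sze75} finds long arithmetic progressions in every set of integers of positive density, and Furstenberg and Katznelson \cite{FK78} extended it to all finite patterns in $\mathbb Z^d$. The smallest pattern that does not lie on a line is the \emph{corner} $(x,y)$, $(x+d,y)$, $(x,y+d)$, with $d\ne0$. Ajtai and Szemer\'edi \cite{ASz74} showed that corner-free subsets of $[N]^2$ have density $o(1)$, and Shkredov \cite{Shk06} obtained the bound $(\log\log N)^{-c}$. In the other direction, Behrend's construction \cite{Beh46} gives corner-free sets of density $\exp(-O((\log N)^{1/2}))$. Later constructions \cite{LS21,Gre21} improve the implied constant.

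A bound for corners implies one for three-term progressions. For progressions, Kelley and Meka \cite{KM23} proved a density bound $\exp(-c(\log N)^{1/12})$. The exponent was raised to $1/9$ by Bloom and Sisask \cite{BS23} and to $1/6-o(1)$ by Raghavan \cite{Rag26}. Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} brought these methods to corners. They proved that a corner-free subset of $G\times G$ has density at most $\exp(-c(\log|G|)^{1/600})$ for every finite abelian group $G$. We know of no later improvement. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every corner-free set $A\subseteq G\times G$, where $G$ is a finite abelian group of order at least $3$, satisfies
\[|A|\le|G|^2\exp\Bigl(-c\Bigl(\frac{\log|G|}{\log\log|G|}\Bigr)^{1/15}\Bigr).\]
\end{theorem}

The same bound holds in $[N]^2$, since reduction modulo $2N$ creates no corners. We do not reach Behrend's exponent $1/2$, and the optimal exponent remains open. Any exponent above $1/6$ would improve on \cite{Rag26}.

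Over finite fields the same proof gives more. The exponent obtained in \cite{JLLOS} for $\mathbb F_2^n$ was $1/178$.

\begin{theorem}\label{thm:ff}
There is an absolute constant $c>0$ such that every corner-free set $A\subseteq\mathbb F_q^n\times\mathbb F_q^n$ satisfies $|A|\le q^{2n}\exp(-cn^{1/12})$.
\end{theorem}

Both theorems follow from a counting statement, Theorem~\ref{thm:count}, whose proof is self-contained.

\subsection{Nonabelian groups}
An argument of Fox, recorded in \cite[Section~1.1]{JLLOS}, transfers Theorem~\ref{thm:main} to all finite groups. The earlier exponent here was $1/1200$.

\begin{corollary}
Let $G$ be a finite group. Suppose that $A\subseteq G\times G$ contains no triple $(x,y)$, $(xg,y)$, $(x,gy)$ with $g\ne1$, or that it contains no triple $(x,y)$, $(xg,y)$, $(x,yg)$ with $g\neq1$. Then $A$ has density at most $\exp(-(\log|G|)^{1/30-o(1)})$. The same bound holds for subsets of $G$ in which $xy=z^2$ forces $x=y=z$.
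\end{corollary}

\begin{proof}
Pyber \cite{Pyb97} showed that $G$ has an abelian subgroup $H$ with $\log|H|\ge c\sqrt{\log|G|}$. Apply Theorem~\ref{thm:main} on each set $xH\times Hy$ in the first case, or $xH\times yH$ in the second, and average. For a set $A'\subseteq G$ as in the last claim, the set $\{(x,y):x^{-1}y\in A'\}$ falls under the second case, because $(ug)(g^{-1}u)=u^2$.
\end{proof}

\subsection{Communication complexity}
In the \textsf{Exactly-N} problem of Chandra, Furst and Lipton \cite{CFL83}, three players must decide whether three numbers in $[N]$ sum to $N$. Each player sees only the numbers of the other two.

\begin{corollary}
Every nondeterministic protocol for three-player \textsf{Exactly-N} uses $\Omega((\log N/\log\log N)^{1/15})$ bits.
\end{corollary}

\begin{proof}
This is the reduction of \cite{CFL83}. If the protocol uses $b$ bits, some transcript is accepted on $\Omega(2^{-b}N^2)$ inputs. A transcript accepted on $(x,y,z+d)$, $(x+d,y,z)$ and $(x,y+d,z)$ is accepted on $(x,y,z)$, which forces $d=0$. So these inputs project injectively to a corner-free subset of $[N]^2$.
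\end{proof}

\subsection{Organization of the paper}
Section~\ref{sec:overview} describes the proof and fixes notation. Sections~\ref{sec:sift} and~\ref{sec:tools} contain the graph-theoretic tools. Section~\ref{sec:bohr} shows that algebraically spread sets define regular graphs, Section~\ref{sec:pseudo} finds an extremal rectangle with spread sides, and Section~\ref{sec:count} counts corners in it. The appendix proves a local form of Chang's lemma.

\section{Overview of the Proof}\label{sec:overview}

Let $A$ have density about $e^{-L}$. A corner is a triple $(x,y,z)$ with $z\ne x+y$ for which $(x,y)$, $(x,z-x)$ and $(z-y,y)$ lie in $A$. It is therefore a triangle in a tripartite graph whose vertices are columns, rows and diagonals.

\subsection{The earlier argument}
We keep the architecture of \cite{JLLOS}. That paper restricts $A$ to a set $X$ of columns, a set $Y$ of rows, and a much denser set of diagonals. It keeps $X$ and $Y$ \emph{algebraically spread}, meaning that they have no density increment on a Bohr set of moderate rank. If there are few triangles, spectral positivity \cite{KM23,KLM24} shows that many pairs of columns, or of rows, have too many common neighbors. A \emph{relative sifting} theorem turns this into a density increment, at a cost independent of the sparsity of $X$ and $Y$. Spreadness is then restored by a recursive decomposition, and the process repeats. We change each of these steps.

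\subsection{A single optimization}
We keep no set of diagonals. Instead we measure the mean square of the density of $A$ on the diagonals of $X\times Y$. We maximize this energy once, with a penalty that is a small power of the densities of $X$ and $Y$. Kelley and Lyu \cite{KL25} used such a penalty for dense graphs. Ours also charges for the ambient Bohr set. A single round of the decomposition of \cite{JLLOS} then produces a near-maximizer with both sides spread (Theorem~\ref{thm:pseudo}). The sets $X$ and $Y$ have density $\exp(-O(L^3))$.

\subsection{Relative sifting}
Maximality says that the degrees from any large set of columns have nearly the expected $L^2$ norm. Theorem~\ref{thm:sift} deduces that large codegrees are exponentially rare, given a crude bound on the $L^S$ norm of the same degrees, with $S\asymp L$. As in \cite{JLLOS}, the proof combines H\"older's inequality with the densification idea of Conlon, Fox and Zhao \cite{CFZ14}. We apply these on an extremal rectangle of the graph of large codegrees, which removes the induction of \cite[Theorem~3.5]{JLLOS} and its losses.

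\subsection{Using spreadness}
The only consequence of spreadness that needs real work is Theorem~\ref{thm:regular}. It bounds the $L^S$ norm of the convolution of a spread set with an arbitrary set $U$. We take an extremal $U$ and show that a random sample essentially identifies it. The pigeonhole argument of Croot and Sisask \cite{CS10} then gives many almost-periods for the $(S/2)$-th power of the convolution. These are almost-periods in $L^2$, so Chang's lemma \cite{Cha02} applies at once, without the long convolution powers of \cite{San12}. Raghavan \cite{Rag26} avoids such powers for self-convolutions, also by passing to a nearly extremal set. Fei \cite{Fei26} and Hosseini, Kelley and Lovett \cite{HKL26} have recently improved almost-periodicity in general; we do not use their results. As in \cite{Rag26}, consecutive Bohr radii differ only by a factor polynomial in $L$.

\subsection{The exponent}
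In Theorem~\ref{thm:regular}, each unit of logarithmic density gained by $X$ or $Y$ costs rank $O(L^9)$ and a factor $L^{-O(1)}$ in the radius. There are $O(L^3)$ units to gain. The final Bohr set thus has rank $O(L^{12})$ and radius $\exp(-O(L^3\log L))$, which accounts for both exponents.

\subsection{Notation}
Averages, norms and inner products on a finite set use the uniform probability measure unless another measure is named. We write $jB$ for the $j$-fold sumset of $B$, and $t_+=\max(t,0)$.

From Section~\ref{sec:bohr} on, $A\subseteq G\times G$ has density $\alpha>0$, and $\eps>0$ is a sufficiently small absolute constant. We put $L=\max(\log(1/\alpha),L_0)$, where $L_0$ is sufficiently large in terms of $\eps$. Constants in $O(\cdot)$ do not depend on $\eps$ unless we write $O_\eps(\cdot)$, and $o(1)$ refers to $L\to\infty$ with $\eps$ fixed. The parameters are
\begin{gather*}
k=2\lceil5L\rceil,\qquad S=\lceil k/\eps\rceil,\qquad p=S^2,\qquad P=\lceil4pL/\eps\rceil,\qquad R=P^2S^3/\eps^2,\\
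\kappa=\eps/3000,\qquad D=L^{20},\qquad\eta=L^{-40},\qquad\theta=L^{-10}.
\end{gather*}
Thus $S$, $p$, $P$ and $R$ have orders $L$, $L^2$, $L^3$ and $L^9$. In Sections~\ref{sec:sift} and~\ref{sec:tools} all parameters are free.

\section{Relative Sifting}\label{sec:sift}

Let $\Omega$ and $Z$ be finite sets and let $a:\Omega\times Z\to[0,\infty)$. Write $a_x=a(x,\cdot)$. For nonempty $U\subseteq\Omega$ write $\mu(U)=|U|/|\Omega|$ and $a_U=\E_{x\in U}a_x$.

\begin{theorem}[Relative sifting]\label{thm:sift}
Let $C$ be a sufficiently large absolute constant. Let $\ell\ge C$ be an integer, and let $P\ge S\ge C\ell$, $p\ge C\ell^2$ and $\sigma\ge e^{-\ell}$. Suppose that $1+a\le e^{\ell P/S}$ and that every nonempty $U\subseteq\Omega$ satisfies
\begin{equation}\label{eq:hyp}
\|a_U\|_S\le2\mu(U)^{-1/P}\qquad\text{and}\qquad\|a_U\|_2\le\sigma\mu(U)^{-1/p}.
\end{equation}
Then $\Pr_{x,y\in\Omega}[\ip{a_x}{a_y}\ge t\sigma^2]\le t^{-\ell}$ for every $t\ge1.01$.
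\end{theorem}

We will twice need to pass from sets to functions.

\begin{fact}\label{fact:layer}
Let $T$ be a linear map from functions on a finite probability space $(\Omega,\beta)$ to a normed space, and let $P>1$. If $\|T1_U\|\le M\beta(U)^{1-1/P}$ for all $U$, then $\|Tu\|\le M\|u\|_1^{1-1/P}\|u\|_\infty^{1/P}$ for all $u\ge0$.
\end{fact}

\begin{proof}
Scale so that $\|u\|_\infty=1$, write $u=\int_0^11_{\{u>s\}}\,ds$, and use concavity.
\end{proof}

For the rest of the section assume the hypotheses of Theorem~\ref{thm:sift}. The first lemma says that, as far as complete bipartite subgraphs can tell, $a$ is bounded by $3e^\ell$.

\begin{lemma}\label{lem:grid}
Let $\mathcal C_s(x_1,\dots,x_s)=\E_z\prod_{i=1}^s(1+a(x_i,z))$. For positive integers $s,m\le S$ we have $\|\mathcal C_s\|_m\le(3e^\ell)^s$.
\end{lemma}

\begin{proof}
For $\mathbf z\in Z^j$ let $u_{\mathbf z}(x)=\prod_{i=1}^j(1+a(x,z_i))$. Then $\E\mathcal C_s^j=\E_{\mathbf z}\|u_{\mathbf z}\|_1^s$. If $j<m$ then $1\le u_{\mathbf z}\le e^{\ell P}$, so \eqref{eq:hyp} and Fact~\ref{fact:layer} give
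\[\E\mathcal C_s^{j+1}=\E_{\mathbf z\in Z^j}\bigl\|\E_xu_{\mathbf z}(x)(1+a_x)\bigr\|_s^s\le(3e^\ell)^s\E_{\mathbf z\in Z^j}\|u_{\mathbf z}\|_1^s=(3e^\ell)^s\E\mathcal C_s^j.\qedhere\]
\end{proof}

For $\Phi:U\to[0,\infty)$ define
\[[\Phi]_q=\max_{\emptyset\ne W\subseteq U}(|W|/|U|)^{1/q}\E_{x\in W}\Phi(x).\]
Then $\Pr[\Phi\ge s]\le([\Phi]_{2q}/s)^{2q}$, and integrating gives $\E\Phi^q\le2[\Phi]_{2q}^q$. The next lemma lets us replace the sparse weight $a(\cdot,z)$ by a set $W$.

\begin{lemma}[Densification]\label{lem:dense}
Let $q$ be an integer with $2\le q\le S/2$, and let $K\ge3e^\ell$. Let $U,V\subseteq\Omega$ satisfy $\mu(U)\mu(V)\ge K^{-q}$. Let $f:U\times V\to[0,K]$, let $0\le b\le K(1+a)$ on $V\times Z$, and put $\Phi_z(x)=\E_{y\in V}f(x,y)b(y,z)$. Then there is $E:Z\to[0,\infty)$ with $\|E\|_q\le K^{-3}$ such that, for all $z$,
\[\E_{x\in U}a(x,z)\Phi_z(x)\le K^{21/q}\bigl(a_U(z)+K^{-3}\bigr)\bigl([\Phi_z]_{2q}+E(z)\bigr).\]
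\end{lemma}

\begin{proof}
For $\mathbf y\in V^q$ write $f(x,\mathbf y)=\prod_if(x,y_i)$ and $b(\mathbf y,z)=\prod_ib(y_i,z)$, and set
\[I(\mathbf y,z)=\E_{x\in U}a(x,z)f(x,\mathbf y),\qquad\xi(\mathbf y)=K^{-7q}+\E_{x\in U}f(x,\mathbf y).\]
Since $I\le K^{17}\xi+I^q/(K^{17}\xi)^{q-1}$, we have
\begin{equation}\label{eq:split}
\E_{x\in U}a(x,z)\Phi_z(x)^q=\E_{\mathbf y}b(\mathbf y,z)I(\mathbf y,z)\le K^{17}\bigl(\E\Phi_z^q+E_1(z)+E_2(z)\bigr),
\end{equation}
where $E_1=K^{-7q}\E_{\mathbf y}b$ and $E_2=K^{-17q}\E_{\mathbf y}bI^q\xi^{1-q}$.

The sets $V^q\subseteq\Omega^q$ and $U^q\times V^q\subseteq\Omega^{2q}$ have density at least $K^{-q^2}$. Lemma~\ref{lem:grid} therefore gives
\[\|\mathcal C_q\|_{L^q(V^q)}\le K^{2q},\qquad\|\mathcal C_{2q}\|_{L^q(U^q\times V^q)}\le K^{3q}.\]
The first bound yields $\E E_1\le K^{-7q}K^qK^{2q}=K^{-4q}$. For $E_2$, consider the function $F(\mathbf x,\mathbf y)=\xi(\mathbf y)^{1-q}\prod_jf(x_j,\mathbf y)$ on $U^q\times V^q$. It satisfies $\|F\|_1\le K^q$ and $\|F\|_\infty\le K^{8q^2}$, so $\|F\|_{q/(q-1)}\le K^{9q}$. By H\"older's inequality,
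\[\E E_2\le K^{-17q}K^q\ip F{\mathcal C_{2q}}\le K^{-4q}.\]
Hence $E=(E_1+E_2)^{1/q}$ has $\|E\|_q\le K^{-3}$. Finally,
\[\E_{x\in U}a(x,z)\Phi_z(x)\le a_U(z)^{1-1/q}\Bigl(\E_{x\in U}a(x,z)\Phi_z(x)^q\Bigr)^{1/q}.\]
Insert \eqref{eq:split}, the bound $\E\Phi_z^q\le2[\Phi_z]_{2q}^q$, and $a_U^{1-1/q}\le K^{3/q}(a_U+K^{-3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sift}]
Suppose that $F=\{(x,y):\ip{a_x}{a_y}\ge t\sigma^2\}$ has density greater than $t^{-\ell}$. Put $q=10^5\ell$ and $K=t^{400\ell}\ge e^{3\ell}$. Let $d(U,V)$ be the density of $F$ in $U\times V$, and choose $U,V$ to maximize
\[d(U,V)\bigl(\mu(U)\mu(V)\bigr)^{1/(200q)}.\]
Then $d(U,V)\ge t^{-\ell}$ and $\mu(U)\mu(V)\ge t^{-200\ell q}\ge K^{-q}$. Let $f=1_F/d(U,V)\le K$ on $U\times V$, and let $\Phi_z(x)=\E_{y\in V}f(x,y)a(y,z)$.

We first bound $[\Phi_z]_{2q}$. Let $W_z\subseteq U$ attain the maximum in its definition. For $j\ge0$ let $Z_j$ be the set of $z$ with $e^{-j-1}<|W_z|/|U|\le e^{-j}$. Apply Lemma~\ref{lem:dense} with $U$ and $V$ interchanged, with $100q$ and $K_j=Ke^j$ in place of $q$ and $K$, and with
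\[b(x,z)=1_{Z_j}(z)1_{W_z}(x)|U|/|W_z|\le K_j.\]
For $z\in Z_j$ the resulting function on $V$ is $\Phi_z'(y)=\E_{x\in W_z}f(x,y)$. The choice of $U$ and $V$ gives $[\Phi_z']_{200q}\le(|U|/|W_z|)^{1/(200q)}\le K_j^{1/(100q)}$. Hence, for $z\in Z_j$,
\[\E_{x\in W_z}\Phi_z(x)=\E_{y\in V}a(y,z)\Phi_z'(y)\le K_j^{1/(2q)}\bigl(a_V(z)+K^{-3}\bigr)\bigl(1+E_j(z)\bigr),\]
where $\|E_j\|_q\le K_j^{-3}$. Multiply by $(|W_z|/|U|)^{1/(2q)}\le e^{-j/(2q)}$ and put $E'=\sum_jE_j$. Then $\|E'\|_q\le2K^{-3}$, and for all $z$,
\[[\Phi_z]_{2q}\le K^{1/q}\bigl(a_V(z)+K^{-3}\bigr)\bigl(1+E'(z)\bigr).\]

Now apply Lemma~\ref{lem:dense} with $b=a$ and average over $z$:
\[t\sigma^2\le\E_{x\in U,\,y\in V}f(x,y)\ip{a_x}{a_y}\le K^{22/q}\E_z(a_U+K^{-3})\bigl((a_V+K^{-3})(1+E')+E\bigr).\]
By \eqref{eq:hyp}, both $\|a_U\|_4$ and $\|a_V\|_4$ are at most $2K^{q/P}\le K$. The last average is therefore $\ip{a_U}{a_V}+O(1/K)$. Also by \eqref{eq:hyp}, $\ip{a_U}{a_V}\le\sigma^2t^{200\ell q/p}\le\sigma^2t^{1/4}$. Since $K^{22/q}\le t^{1/4}$ and $1/K\le e^{-\ell}\sigma^2$, we obtain $t^{1/2}\le1+O(e^{-\ell})$. This is false when $C$ is large.
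\end{proof}

\section{Spectral Positivity and Averaging}\label{sec:tools}

Upper bounds on inner products within two families of vectors give lower bounds on inner products between them. This is the spectral positivity argument of \cite{KM23,KLM24}, in the form we need.

\begin{lemma}\label{lem:spec}
Let $0<\gamma\le1/100$ and let $k\ge2$ be even. Let $(v_i)$ and $(w_j)$ be finite families in a real inner product space, and let $u$ be a unit vector. Suppose that
\[\Pr_{i,i'}[\ip{v_i}{v_{i'}}\ge t]\le t^{-k/\gamma^2}\qquad\text{for all }t\ge1+\gamma,\]
and likewise for $(w_j)$. Then
\[\Pr_{i,j}\bigl[\ip{v_i}u\ge1-\gamma,\ \ip{w_j}u\ge1-\gamma,\ \ip{v_i}{w_j}<1-26\gamma\bigr]\le3^{-k}.\]
\end{lemma}

\begin{proof}
Let $v_i'=v_i-\ip{v_i}uu$ if $\ip{v_i}u\ge1-\gamma$, and $v_i'=0$ otherwise. Define $w_j'$ similarly. For random $i,i'$ put $\phi=\ip{v_i}{v_{i'}}$ and $\xi=\ip{v_i'}{v_{i'}'}$. Then $\xi_+\le3\gamma+(\phi-1-\gamma)_+$, and
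\[\E(\phi-1-\gamma)_+^{k+1}\le(k+1)\int_{1+\gamma}^\infty t^{k-k/\gamma^2}\,dt\le e^{-k/(4\gamma)}\le\gamma^{k+1}.\]
So $\|\xi_+\|_{k+1}\le4\gamma$. The odd moment $\E\xi^{k+1}=\|\E_i(v_i')^{\otimes(k+1)}\|^2$ is nonnegative, whence $\|\xi\|_k\le\|\xi\|_{k+1}\le8\gamma$. The same holds for the second family. By Cauchy--Schwarz,
\[\E_{i,j}\ip{v_i'}{w_j'}^k=\bigl\langle\E_i(v_i')^{\otimes k},\E_j(w_j')^{\otimes k}\bigr\rangle\le(8\gamma)^k.\]
On the event in the statement $\ip{v_i'}{w_j'}<-24\gamma$, so Markov's inequality finishes the proof.
\end{proof}

The following fact is Markov's inequality applied to $1+C\eps-\zeta$.

\begin{fact}\label{fact:markov}
If $\zeta\le1+C\eps$ and $\E\zeta\ge1-\eps$, then $\Pr[\zeta<1-\sqrt\eps]\le(C+1)\sqrt\eps$.
\end{fact}

\section{Bohr Sets and Algebraic Spreadness}\label{sec:bohr}

\subsection{Bohr sets}
For a set $\Gamma$ of characters of $G$ and $\rho>0$, the Bohr set of rank $|\Gamma|$ and radius $\rho$ is
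\[B(\Gamma,\rho)=\{x\in G:|\arg\chi(x)|\le2\pi\rho\text{ for all }\chi\in\Gamma\}.\]
We regard $\Gamma$ and $\rho$ as part of the data. Covering by cubes of side $\rho$ in $(\mathbb R/\mathbb Z)^\Gamma$ gives the standard bounds
\begin{equation}\label{eq:size}
|B(\Gamma,2\rho)|\le4^{|\Gamma|}|B(\Gamma,\rho)|,\qquad|B(\Gamma,\rho)|\ge\lceil1/\rho\rceil^{-|\Gamma|}|G|.
\end{equation}
We use a one-sided version of Bourgain's regularity condition \cite{Bou99}.

\begin{definition}
A Bohr set $B=B(\Gamma,\rho)$ is \emph{admissible} if $|\Gamma|\le D$, $\rho\le1$, and $|B(\Gamma,t\rho)|\le t^{2D}|B|$ for all $t\ge1$. Its \emph{cost} is
\[c(B)=\frac{|\Gamma|}R+\eps\Bigl\lceil\frac{\log(1/\rho)}{\log(1/\eta)}\Bigr\rceil.\]
We write $B'\prec B$ if $B'=B(\Gamma',\rho')$ is admissible, $\Gamma'\supseteq\Gamma$ and $\rho'\le\eta\rho$. If moreover $\Gamma'=\Gamma$ and $\rho'\ge\eta\rho/2$, we call $B'$ a \emph{successor} of $B$.
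\end{definition}

Let $|\Gamma|\le D$ and $0<\rho_0\le1/2$. The function $\rho\mapsto|B(\Gamma,\rho)|\rho^{-2D}$ is upper semicontinuous, and by \eqref{eq:size} it does not increase when $\rho$ is doubled. Its maximum on $[\rho_0,\infty)$ is thus attained in $[\rho_0,2\rho_0]$, and this gives an admissible radius. In particular every admissible $B$ has a successor, whose cost is at most $c(B)+2\eps$. Only finitely many values of the cost lie below any given bound, so the maxima taken in Section~\ref{sec:pseudo} exist.

\begin{definition}
Let $B'$ be a Bohr set. A nonempty set $Q\subseteq G$ is \emph{$B'$-stable} if $|Q+jB'|\le e^{j\theta}|Q|$ for all $j\ge1$.
\end{definition}

Suppose that $B=B(\Gamma,\rho)$ is admissible, $B\subseteq Q\subseteq B(\Gamma,(1+2\eta)\rho)$ and $B'\subseteq B(\Gamma,\eta\rho)$. Then
\begin{equation}\label{eq:stable}
|Q+jB'|\le(1+(j+2)\eta)^{2D}|B|\le e^{j\theta}|B|\qquad(j\ge1).
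\end{equation}
So $Q$ and its translates are $B'$-stable, and $|Q|=(1+o(1))|B|$.

Stable sets have smooth majorants, similar to the smoothed Bohr sets of \cite{Gre05}.

\begin{lemma}\label{lem:smooth}
If $Q$ is $B'$-stable, there is a probability measure $\beta$ on $G$ with $\beta\ge1_Q/(2|Q|)$ and $\beta(x+t)\le e^{2\theta}\beta(x)$ for all $x\in G$ and $t\in B'$.
\end{lemma}

\begin{proof}
Let $j(x)$ be the least $j\ge0$ with $x\in Q+jB'$, or $\infty$ if there is none. Take $\beta(x)$ proportional to $e^{-2\theta j(x)}$, and note that
\[\sum_xe^{-2\theta j(x)}=(1-e^{-2\theta})\sum_{j\ge0}e^{-2\theta j}|Q+jB'|\le2|Q|.\qedhere\]
\end{proof}

The next lemma is a variant of Sanders's local form \cite{San12b} of Chang's lemma. It is proved in Appendix~\ref{app:chang}.

\begin{lemma}\label{lem:chang}
Let $B=B(\Gamma,\rho)$ be admissible, and let $H\ge1$ satisfy $|\Gamma|+64H\le D$. Let $\cT\subseteq B$ with $|\cT|\ge e^{-H}|B|$. Then there is $B'\prec B$, of rank at most $|\Gamma|+64H$ and radius at least $\eta\rho/2$, such that $|\chi(t)-1|=O(\theta)$ whenever $t\in B'$ and $\chi$ is a character with $|\E_{\cT}\chi|\ge1/2$.
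\end{lemma}

\subsection{Spread sets define regular graphs}
By a \emph{set in $B$} we mean a nonempty subset $Y$ of a translate of $B$. Its \emph{density} is $|Y|/|B|$.

\begin{definition}[Algebraic spreadness]
Let $B$ be admissible. A set $Y$ in $B$ of density $\delta$ is \emph{spread} if
\[|Y\cap(y+B')|\le e^{\eps+c(B')-c(B)}\delta|B'|\qquad\text{for all }B'\prec B\text{ and }y\in G.\]
\end{definition}

\begin{theorem}\label{thm:regular}
Let $B$ be admissible of rank at most $D/2$, and let $B_3$ be obtained from $B$ by passing to a successor three times. Let $Y$ be a spread set in $B$ of density $\delta\ge e^{-P}$, and let $Q_1,Q_2$ be $B_3$-stable. Then every nonempty $U\subseteq Q_1$ satisfies
\[\Bigl\|\E_{x\in U}1_Y(\cdot-x)\Bigr\|_{L^S(Q_2)}\le(1+O(\eps))\,\delta\,(|Q_1|/|U|)^{1/P}.\]
\end{theorem}

\begin{proof}
Let $\beta$ and $\beta'$ be the measures that Lemma~\ref{lem:smooth} gives for $Q_1$ and $Q_2$. In this proof, norms in the variable $x$ refer to $\beta$. Norms and averages in $z,z'$ refer to $\beta'$. Define
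\[Tu(z)=\delta^{-1}\E_{x\sim\beta}u(x)1_Y(z-x),\qquad M=\max_{U\subseteq G,\ \beta(U)>0}\frac{\|T1_U\|_S}{\beta(U)^{1-1/P}}.\]
For $U\subseteq Q_1$, the function $u=1_U/(|U|\beta)$ has $\|u\|_1=1$ and $\|u\|_\infty\le2|Q_1|/|U|$. Also $\|Tu\|_{L^S(Q_2)}\le2^{1/S}\|Tu\|_S$. By Fact~\ref{fact:layer} it therefore suffices to show that $M\le1+O(\eps)$. We may assume $M\ge e^\eps$.

\medskip\noindent\emph{Step 1: an extremal set.}
Let $U$ attain the maximum, and let $\mu$ be $\beta$ conditioned on $U$. Define $\lambda$ by $e^\lambda=M\beta(U)^{-1/P}=\|T1_U\|_S/\beta(U)$. Then
\[\eps\le\lambda\le P,\qquad\beta(U)\ge e^{-P\lambda},\qquad M\le e^\lambda.\]
We will show that $\lambda=O(\eps)$. Put
\[g=e^{-\lambda}1_Y/\delta\le e^P,\qquad\psi(z)=\E_{x\sim\mu}g(z-x),\qquad\Theta(x)=\E_zg(z-x)\psi(z)^{S-1}.\]
Then $\|\psi\|_S=1$ and $\E_\mu\Theta=1$. By Fact~\ref{fact:layer}, every $u\ge0$ satisfies
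\begin{equation}\label{eq:ext}
\Bigl\|\E_{x\sim\beta}u(x)g(\cdot-x)\Bigr\|_S\le\|u\|_1^{1-1/P}\bigl(\beta(U)\|u\|_\infty\bigr)^{1/P}.
\end{equation}
Take $u=1_{\{\Theta\ge s\}}$ and pair with $\psi^{S-1}$. H\"older's inequality gives
\begin{equation}\label{eq:weak}
\beta(\Theta\ge s)\le s^{-P}\beta(U)\qquad(s>0).
\end{equation}
In particular $\E_\mu(\Theta-1)^2=\E_\mu\Theta^2-1\le\int_1^\infty2s^{1-P}\,ds\le3/P$.

\medskip\noindent\emph{Step 2: estimating $\Theta$ from a sample.}
Let $\omega=\eps/S$ and $n=\lceil1000S/\omega\rceil$. Note that $1/P=o(\omega^2)$ and $\theta=o(\omega)$. A \emph{block} is an array $(x_{il})$ of points of $G$, with $i\in[S-1]$ and $l\in[n]$. It defines
\[\widehat\Theta(x)=\E_zg(z-x)\prod_{i=1}^{S-1}\psi_i(z),\qquad\text{where }\psi_i(z)=\frac1n\sum_{l=1}^ng(z-x_{il}).\]
Draw the entries independently from $\mu$. Then $\E\widehat\Theta(x)=\Theta(x)$ for every $x\in G$.

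To bound the variance, let $J(z,z')=\E_{x\sim\mu}g(z-x)g(z'-x)$. By \eqref{eq:ext} with $u=1_Ug(z-\cdot)/\beta(U)$ we have $\|J(z,\cdot)\|_S\le e\psi(z)^{1-1/P}$, and so $\|J\|_S\le e$. Write $J_0(z,z')=\psi(z)\psi(z')$. The expectation of $\psi_i(z)\psi_i(z')$ is at most $J_0+J/n$. Hence
\begin{align*}
\E_{x\sim\mu}\operatorname{Var}\widehat\Theta(x)&\le\E_{z,z'}J\bigl((J_0+J/n)^{S-1}-J_0^{S-1}\bigr)\\
&\le\frac Sn\E_{z,z'}J^2(J_0+J/n)^{S-2}\le\frac Sne^2(1+e/n)^{S}\le\frac{8\omega}{1000},
\end{align*}
where the third inequality is H\"older's.

\medskip\noindent\emph{Step 3: a test for large $\Theta$.}
A \emph{sample} $\mathbf x\in G^N$ consists of $m=16P$ blocks, so that $N=O(PS^3/\eps)$. It defines functions $\widehat\Theta_1,\dots,\widehat\Theta_m$. Say that $x$ \emph{passes} if
\[\frac1m\sum_j\widehat\Theta_j(x)\ge1-\omega\qquad\text{and}\qquad\frac1m\sum_j(\widehat\Theta_j(x)-1)^2\le\omega.\]
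Say that $x$ \emph{weakly passes} if these hold with $2\omega$ in place of $\omega$. Let $s_0=e^{-33\omega}$. Call $x$ a \emph{false positive} if it weakly passes and $\Theta(x)\le s_0$. Call the sample \emph{good} if the passing points have $\mu$-measure at least $3/4$ and the false positives have $\beta$-measure at most $\beta(U)/8$. We claim that $\mathbf x\sim\mu^{\otimes N}$ is good with probability at least $1/2$.

Let $x\sim\mu$ be independent of $\mathbf x$. By Steps 1 and 2, the mean square distance of the first average from $1$ is $O(1/P)=o(\omega^2)$. The second average has expectation at most $\omega/100$. So $x$ passes with probability at least $0.99-o(1)$, and the first condition for goodness fails with probability at most $0.05$.

Now fix $x\in G$ with $\Theta=\Theta(x)\le1$, and suppose that it weakly passes. Since $\log\frac{1+y}2\ge\frac{y-1}2-\frac{(y-1)^2}4$ for $y\ge0$, we have $\prod_j\frac12(1+\widehat\Theta_j(x))\ge e^{-2\omega m}$. Moreover $\widehat\Theta_j(x)\ge1/2$ for at least half of the indices $j$. The variables $\widehat\Theta_j(x)$ are independent and nonnegative with mean $\Theta$, so Markov's inequality gives
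\[\Pr[x\text{ weakly passes}]\le\min\Bigl\{e^{2\omega m}\Bigl(\frac{1+\Theta}2\Bigr)^m,\ 2^m(2\Theta)^{m/2}\Bigr\}\le e^{32\omega P}\Theta^{2P}.\]
Here we used $(1+\Theta)/2\le\Theta^{1/8}$ for $1/64\le\Theta\le1$, and $8\Theta\le\Theta^{1/2}$ for $\Theta\le1/64$. By \eqref{eq:weak}, the expected $\beta$-measure of the false positives is at most
\[e^{32\omega P}\int_0^{s_0}2Ps^{2P-1}s^{-P}\beta(U)\,ds=2e^{-\omega P}\beta(U)=o(\beta(U)).\]
This proves the claim.

\medskip\noindent\emph{Step 4: almost-periods.}
The good samples have $\beta^{\otimes N}$-measure at least $\frac12e^{-NP\lambda}$. Adding the same $t\in B_3$ to every entry changes this measure by a factor at most $e^{2\theta N}$. By averaging there is $\mathbf x\in G^N$ such that
\[\cT=\{t\in B_3:\mathbf x+t\text{ is good}\}\quad\text{satisfies}\quad|\cT|\ge e^{-H}|B_3|,\quad\text{where }H=2NP\lambda.\]
Let $\Psi=(\beta'\psi^S)^{1/2}$, a unit vector in $\ell^2(G)$ with counting measure. We show that
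\begin{equation}\label{eq:period}
\|\Psi(\cdot+t)-\Psi\|_{\ell^2}^2=O(\eps)
\end{equation}
whenever $t=t_2-t_1$ with $t_1,t_2\in\cT$.

Translating both the sample and $x$ by $t$ has the same effect on $\widehat\Theta_j(x)$ as translating $\beta'$. It thus changes $\widehat\Theta_j(x)$ by a factor at most $e^{4\theta}$. So if $x$ passes for $\mathbf x+t_1$, then $x+t$ weakly passes for $\mathbf x+t_2$. Since both samples are good, the set
\[V=\{x\in U:\Theta(x)>s_0\text{ and }\Theta(x+t)>s_0\}\]
has $\beta(V)\ge(\frac34-\frac18-\frac18e^{4\theta})\beta(U)\ge\beta(U)/3$.

Let $\varphi(z)=\E_{x\sim\beta}[g(z-x)\mid x\in V]$ and $\Phi=(\beta'\varphi^S)^{1/2}$. By \eqref{eq:ext}, $\|\Phi\|_{\ell^2}^2\le3^{S/P}=1+o(1)$. For $h\in\{0,t\}$, the quantity $\E_z\varphi(z-h)\psi(z)^{S-1}$ is an average of $\Theta(x+h)$ over $x\in V$, and so is at least $s_0$. Jensen's inequality for the probability measure $\Psi^2$ now gives
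\[\sum_z\Phi(z-h)\Psi(z)\ge e^{-2\theta}\E_z\varphi(z-h)^{S/2}\psi(z)^{S/2}\ge e^{-2\theta}s_0^{S/2}=1-O(\eps).\]
Thus $\Phi$ and $\Phi(\cdot-t)$ are both within $O(\sqrt\eps)$ of $\Psi$, which proves \eqref{eq:period}.

\medskip\noindent\emph{Step 5: a density increment.}
Since $\eps$ is small, $64H\le R\lambda/2\le D/2$. Lemma~\ref{lem:chang}, applied to $\cT$, gives $B'\prec B_3$ with $c(B')\le c(B)+8\eps+\lambda/2$. By Parseval's identity there is a probability measure $\pi$ on characters such that the left side of \eqref{eq:period} equals $\E_{\chi\sim\pi}|\chi(t)-1|^2$ for all $t$. Averaging over $t_1,t_2\in\cT$ gives $\E_{\chi\sim\pi}(1-|\E_\cT\chi|^2)=O(\eps)$. So the characters with $|\E_\cT\chi|<1/2$ have $\pi$-measure $O(\eps)$, and \eqref{eq:period} holds for every $t\in B'$ as well.

Draw $z$ from $\Psi^2$ and $t$ uniformly from $B'$. With probability $1-O(\eps)$ we have $\Psi(z+t)\ge\Psi(z)/2$, and hence $\psi(z+t)\ge(1-o(1))\psi(z)$. The probability that $\psi(z)<e^{-\eps}$ is at most $e^{-\eps S}=o(1)$. So some $z$ satisfies $\E_{t\in B'}\psi(z+t)\ge1-O(\eps)$. As $\psi$ is an average of translates of $g$, the set $Y$ has density at least $(1-O(\eps))e^\lambda\delta$ on a translate of $B'$. Spreadness bounds this density by $e^{9\eps+\lambda/2}\delta$. Hence $\lambda=O(\eps)$.
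\end{proof}

\section{Energy and Pseudorandomization}\label{sec:pseudo}

For $w:G\times G\to[0,\infty)$ and $Z\subseteq G$, define the \emph{energy}
\[\cE_Z(w)=\sum_{z\in Z}\frac{\bigl(\sum_{x+y=z}w(x,y)1_A(x,y)\bigr)^2}{\sum_{x+y=z}w(x,y)},\qquad\cE=\cE_G,\]
with $0/0=0$. We identify sets with their indicators. By Cauchy--Schwarz, $\cE_Z$ is subadditive. It is also homogeneous of degree one, and hence convex. Every set $F$ satisfies $\cE(F)\le|A\cap F|$.

A \emph{configuration} $(X,Y,B)$ consists of an admissible Bohr set $B$ and two sets $X,Y$ in $B$, of densities $\delta_X,\delta_Y$. Put
\[\en(X,Y)=\frac{\cE(X\times Y)}{|X||Y|}\le1,\qquad\wt(X,Y,B)=\frac{e^{\kappa c(B)}}{\delta_X\delta_Y}\ge1.\]

\begin{theorem}\label{thm:pseudo}
There is a configuration $(X,Y,B)$ such that:
\begin{enumerate}
\item $X$ and $Y$ are spread in $B$;
\item $\en(X,Y)\ge e^{-2L}/2$ and $\wt(X,Y,B)\le e^{3pL}$;
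\item every configuration $(X',Y',B')$ satisfies
\[\en(X',Y')\le(1+\eps)\en(X,Y)\Bigl(\frac{\wt(X',Y',B')}{\wt(X,Y,B)}\Bigr)^{1/p}.\]
\end{enumerate}
\end{theorem}

We first describe two ways to split a set. Call a random nonempty subset $X'\subseteq X$ \emph{unbiased} if a uniform point of $X'$ is uniformly distributed on $X$.

\begin{lemma}\label{lem:split}
Let $X$ be a set of density $\delta$ in an admissible Bohr set $B$.
\begin{enumerate}
\item \emph{(Cutting.)} For each $B'\prec B$ there is an unbiased $X'\subseteq X$ in $B'$ whose density $\delta'$ satisfies $\E[\delta/\delta']\le e^\theta$.
\item \emph{(Peeling at rate $r\in(0,1]$.)} There are a random $B'\prec B$ and an unbiased $X'\subseteq X$ in $B'$, of density $\delta'$, such that $\xi=e^{r(c(B')-c(B))}\delta/\delta'$ satisfies $\E\xi^{1/2}\le3$, and
\begin{equation}\label{eq:peel}
|X'\cap(x+B'')|\le e^{r(c(B'')-c(B'))}\delta'|B''|\qquad\text{for all }B''\prec B'\text{ and }x\in G.
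\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $x$ with probability $|X\cap(x+B')|/(|X||B'|)$ and let $X'=X\cap(x+B')$. Then $\E[\delta/\delta']=|X+B'|/|B|\le e^\theta$ by \eqref{eq:stable}.

For (2), partition $X$ greedily. If $X^*$ is the part not yet removed, choose $B'\prec B$ and $x$ to maximize $e^{-rc(B')}|X^*\cap(x+B')|/|B'|$, and remove the piece $X^*\cap(x+B')$. Maximality gives \eqref{eq:peel}. By (1), $X^*$ has density at least $e^{-\theta}|X^*|/|B|$ on some translate of a successor of $B$. So the piece has $\xi\le2|X|/|X^*|$. Now choose a piece with probability proportional to its size. Pieces with $\xi\ge s$ are removed only once $|X^*|\le2|X|/s$. Hence $\Pr[\xi\ge s]\le2/s$, and $\E\xi^{1/2}\le2\sqrt2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
Choose $(X_0,Y_0,B_0)$ to maximize $\en\cdot\wt^{-1/p}$, and write $\en_0,\wt_0$ for its two values. The configuration $(G,G,B(\emptyset,1))$ has $\en\ge\alpha^2$ and $\wt=1$. Hence $\en_0\ge e^{-2L}$ and $\wt_0\le e^{2pL}$. We perform four random steps, modelled on the one-round decomposition in \cite[Section~6.3]{JLLOS}:
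\begin{enumerate}
\item[(i)] peel $X_0$ at rate $\kappa$, obtaining $X_1$ in $B_1$;
\item[(ii)] cut $Y_0$, obtaining $Y_1$ in $B_1$;
\item[(iii)] peel $Y_1$ at rate $1$, obtaining $Y_2$ in $B_2\prec B_1$;
\item[(iv)] cut $X_1$, obtaining $X_2$ in $B_2$.
\end{enumerate}
Write $\en_2,\wt_2$ for the values of $(X_2,Y_2,B_2)$. A uniform point of $X_2\times Y_2$ is uniform on $X_0\times Y_0$, so $\E\en_2\ge\en_0$ by convexity.

Let $\xi_1,\xi_3$ be the variables $\xi$ of the peeling steps, and let $\xi_2,\xi_4$ be the ratios $\delta/\delta'$ of the cutting steps. Put $\Xi=\max(1,\xi_1\xi_2\xi_3\xi_4)$ and $\Delta=c(B_2)-c(B_1)\ge0$. Successive conditioning gives $\E\Xi^{1/2}\le82$. By maximality,
\begin{equation}\label{eq:ratio}
\Bigl(\frac{\en_2}{\en_0}\Bigr)^p\le\frac{\wt_2}{\wt_0}=\xi_1\xi_2\xi_3\xi_4e^{-(1-\kappa)\Delta}\le\Xi e^{-\Delta/2}.
\end{equation}
The variable $\Xi^{1/p}-\en_2/\en_0$ is therefore nonnegative, with mean at most $82^{2/p}-1\le10/p$. By Markov's inequality, with probability at least $0.8$ we have
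\begin{equation}\label{eq:near}
\en_2\ge(1-100/p)\en_0\qquad\text{and}\qquad\Xi\le820^2.
\end{equation}
In that case \eqref{eq:ratio} gives $\Delta\le230$.

Condition on an outcome of (i)--(iii) with $\Delta\le230$. By \eqref{eq:peel} for $X_1$ we have $\xi_4\ge e^{-\kappa\Delta}\ge1-230\kappa$, while $\E\xi_4\le e^\theta$. So $\xi_4>1+2400\kappa$ with probability at most $0.1$. We may thus fix an outcome in which \eqref{eq:near} holds and $\xi_4e^{\kappa\Delta}\le e^\eps$.

The set $Y_2$ is spread by \eqref{eq:peel}. For $B''\prec B_2$, \eqref{eq:peel} bounds the density of $X_2\subseteq X_1$ on any translate of $B''$ by
\[e^{\kappa(c(B'')-c(B_1))}\frac{|X_1|}{|B_1|}=\xi_4e^{\kappa\Delta}e^{\kappa(c(B'')-c(B_2))}\frac{|X_2|}{|B_2|}.\]
So $X_2$ is spread too. Conclusions (2) and (3) for $(X_2,Y_2,B_2)$ follow from \eqref{eq:near}, the bound $\wt_2\le820^2\wt_0$, and the choice of $(X_0,Y_0,B_0)$.
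\end{proof}

\section{Counting Corners}\label{sec:count}

Fix the configuration $(X,Y,B)$ of Theorem~\ref{thm:pseudo}, with $B=B(\Gamma,\rho)$, and put $\sigma^2=\en(X,Y)$. After translating $A$ we may assume $X,Y\subseteq B$. Conclusion (2) gives
\begin{equation}\label{eq:params}
2^{-k}=o(\sigma^2),\qquad\delta_X\delta_Y\ge e^{-3pL}\ge e^{-\eps P},\qquad c(B)=O_\eps(L^3).
\end{equation}
In particular $|\Gamma|=O_\eps(L^{12})\le D/2$.

Let $B_1,B_2,B_3$ now denote consecutive successors of $B$. From here on, stable means $B_3$-stable. Define
\[W=B_1+B_2,\qquad W^+=B_1+2B_2,\qquad Q=B+W^+.\]
By \eqref{eq:stable}, the symmetric sets $B_1,B_2,W,W^+,Q$ are stable. Moreover $|W^+|=(1+o(1))|B_1|$ and $|Q|=(1+o(1))|B|$.

\subsection{Localization}
We first show that no stable window holds too much of $X$, or too much energy.

\begin{lemma}\label{lem:upper}
Let $Q_1,Q_2$ be stable, let $U\subseteq X\cap Q_1$, and put $\upsilon=|U|/(\delta_X|Q_1|)$. Then $\upsilon\le1+O(\eps)$. For every $V\subseteq Y\cap Q_2$, both $\cE(U\times V)$ and $\cE_{Q_2}(U\times Y)$ are at most
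\[(1+O(\eps))\,\upsilon^{1-1/p}\sigma^2\delta_X\delta_Y|Q_1||Q_2|.\]
The same holds with the two coordinates interchanged.
\end{lemma}

\begin{proof}
In the case of $\cE_{Q_2}$, take $V=Y$ below. Write $U^x=U\cap(x+B_3)$ and $V^y=V\cap(y+B_3)$, and put $s_x=|U^x|/(\delta_X|B_3|)$ and $t_y=|V^y|/(\delta_Y|B_3|)$. Spreadness gives $s_x,t_y\le e^{7\eps}$. Since $\sum_xs_x=\upsilon|Q_1|$ and $s_x$ vanishes off $Q_1+B_3$, we get $\upsilon\le1+O(\eps)$. H\"older's inequality also gives $\sum_xs_x^{1-1/p}\le e^\theta\upsilon^{1-1/p}|Q_1|$.

By Theorem~\ref{thm:pseudo}(3), applied to $(U^x,V^y,B_3)$,
\[\cE(U^x\times V^y)\le(1+O(\eps))\,s_x^{1-1/p}\sigma^2\delta_X\delta_Y|B_3|^2.\]
Now use subadditivity and the identity $1_{U\times V}=|B_3|^{-2}\sum_{x,y}1_{U^x\times V^y}$. Only $y\in Q_2+B_3$ contributes to $\cE(U\times V)$, and only $y\in Q_2+2B_3-x$ contributes to $\cE_{Q_2}(U\times Y)$. In both cases there are at most $e^{2\theta}|Q_2|$ such $y$ for each $x$.
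\end{proof}

For a base point $(x_0,y_0)$ define
\[X_0=X\cap(x_0+W^+),\quad Y_0=Y\cap(y_0+W^+),\quad X_1=X\cap(x_0+W),\quad Z=x_0+y_0+B_2.\]
Let $n(z)=|X_1\cap(z-Y)|$ and $\bar n=\delta_X\delta_Y|B_1|$. The next lemma plays the role of the choice of a great pair in \cite[Section~7]{JLLOS}.

\begin{lemma}\label{lem:base}
There is a base point such that:
\begin{enumerate}
\item[(a)] $|X\cap(x_0+B_1)|\ge(1-\sqrt\eps)\delta_X|B_1|$ and $|Y\cap(y_0+B_1)|\ge(1-\sqrt\eps)\delta_Y|B_1|$;
\item[(b)] $\cE(X_0\times Y_0)\ge(1-\sqrt\eps)\sigma^2\bar n|B_1|$;
\item[(c)] $\cE_Z(X_1\times Y)\ge(1-\sqrt\eps)\sigma^2\bar n|Z|$;
\item[(d)] $n(z)\ge(1-52\sqrt\eps)\bar n$ for all but at most $2^{-k}|Z|$ elements $z\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $(x_0,y_0)$ uniformly from $Q\times Q$. Each point $(x,y)\in X\times Y$ lies in $X_0\times Y_0$ for exactly $|W^+|^2$ base points. It satisfies $x\in X_1$ and $x+y\in Z$ for exactly $|W||B_2|$ base points. By convexity, the left sides of (b) and (c) have means at least $(1-o(1))\sigma^2\bar n|B_1|$ and $(1-o(1))\sigma^2\bar n|Z|$. The left sides in (a) have means $(1-o(1))\delta_X|B_1|$ and $(1-o(1))\delta_Y|B_1|$. Lemma~\ref{lem:upper} supplies upper bounds that match these up to a factor $1+O(\eps)$. By Fact~\ref{fact:markov}, (a)--(c) hold with probability $1-O(\sqrt\eps)$.

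For (d), define vectors in $L^2(W)$, indexed by $x,y\in Q$, by
\[v_x(h)=1_X(x+h)/\delta_X,\qquad w_y(h)=1_Y(y-h)/\delta_Y.\]
Fix $y$ with $w_y\ne0$. Let $U=(y-Y)\cap W$ and $\upsilon=|U|/(\delta_Y|W|)$, so that $\upsilon\le1+O(\eps)$. Then $\ip{w_y}{w_{y'}}=\upsilon\delta_Y^{-1}\E_{h\in U}1_Y(y'-h)$. By Theorem~\ref{thm:regular} and \eqref{eq:params}, this function of $y'$ has $L^S(Q)$ norm at most $(1+O(\eps))\upsilon(\upsilon\delta_Y)^{-1/P}\le1+O(\eps)$. Hence $\Pr_{y,y'}[\ip{w_y}{w_{y'}}\ge t]\le t^{-S/2}$ for $t\ge1+2\sqrt\eps$. The same holds for $(v_x)$. So Lemma~\ref{lem:spec} applies with $\gamma=2\sqrt\eps$ and $u$ the constant function $1$.

Fix $t\in B_2$, and note that $y_0+t+W\supseteq y_0+B_1$. If (a) holds, then $y_0+t\in Y+W\subseteq Q$, and both $\ip{v_{x_0}}u$ and $\ip{w_{y_0+t}}u$ are at least $1-\gamma$. Moreover $n(x_0+y_0+t)\ge\ip{v_{x_0}}{w_{y_0+t}}\bar n$. So the probability that (a) holds and $n(x_0+y_0+t)<(1-52\sqrt\eps)\bar n$ is at most $3^{-k}$. By Markov's inequality, the probability that (a) holds and (d) fails is at most $(2/3)^k=o(1)$.
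\end{proof}

\subsection{The two graphs on the diagonals}
Fix such a base point. Define functions on $X_0\times Z$ and $Y_0\times Z$ by
\[a(x,z)=1_A(x,z-x)1_Y(z-x)/\delta_Y,\qquad b(y,z)=1_A(z-y,y)1_X(z-y)/\delta_X.\]
We use the notation of Section~\ref{sec:sift}, with $\Omega=X_0$ for $a$ and $\Omega=Y_0$ for $b$.

\begin{lemma}\label{lem:hyp}
There is $\sigma'\in[\sigma,(1+O(\eps))\sigma]$ such that $a$ and $b$ both satisfy \eqref{eq:hyp} with $\sigma'$ in place of $\sigma$.
\end{lemma}

\begin{proof}
We treat $a$; the proof for $b$ is symmetric. Let $U\subseteq X_0$ be nonempty and put $\upsilon=|U|/(\delta_X|W^+|)$. By (a), $\upsilon\ge\mu(U)/2$. Let $\nu(z)=\delta_Y^{-1}\E_{x\in U}1_Y(z-x)$, so that $a_U\le\nu$. Theorem~\ref{thm:regular} and \eqref{eq:params} give
\[\|\nu\|_S\le(1+O(\eps))(\upsilon\delta_X)^{-1/P}\le(1+O(\eps))\mu(U)^{-1/P}.\]
This proves the first bound in \eqref{eq:hyp}. Next, $\cE_Z(U\times Y)=\delta_Y|U|\sum_{z\in Z}a_U(z)^2/\nu(z)$, so Lemma~\ref{lem:upper} gives
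\[\E_za_U^2/\nu\le(1+O(\eps))\sigma^2\mu(U)^{-1/p}.\]
Splitting according to whether $\nu(z)\le e^\eps\|\nu\|_S$, we find
\[\|a_U\|_2^2\le e^\eps\|\nu\|_S\E_za_U^2/\nu+e^{-\eps(S-2)}\|\nu\|_S^2\le(1+O(\eps))\sigma^2\mu(U)^{-2/p}.\]
The last step uses $P\ge p$ and $e^{-\eps S}\le e^{-k}=o(\sigma^2)$.
\end{proof}

\begin{lemma}\label{lem:common}
There is a unit vector $u\in L^2(Z)$ such that $\ip{a_{X_0}}u$ and $\ip{b_{Y_0}}u$ are both at least $(1-O(\sqrt\eps))\sigma$.
\end{lemma}

\begin{proof}
Let $h(z)$ be the number of points of $A\cap(X_1\times Y)$ on the diagonal $x+y=z$, so that $h\le n$. In the sum $\cE_Z(X_1\times Y)=\sum_{z\in Z}h(z)^2/n(z)$, the exceptional elements in (d) contribute at most $2^{-k}\bar n|Z|=o(\sigma^2\bar n|Z|)$. Hence (c) and (d) give $\|h\|_2\ge(1-O(\sqrt\eps))\sigma\bar n$.

For $z\in Z$, each point counted by $h(z)$ has $x\in X_0$. It also has $y\in Y_0$, because $z-x\in y_0+B_2+W=y_0+W^+$. So $a_{X_0}\ge h/(\delta_Y|X_0|)$ and $b_{Y_0}\ge h/(\delta_X|Y_0|)$ pointwise. By Lemma~\ref{lem:upper}, both denominators are at most $(1+O(\eps))\bar n$. Take $u=h/\|h\|_2$.
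\end{proof}

\subsection{Completing the proof}

\begin{theorem}\label{thm:count}
Let $G$ be a finite abelian group of exponent $r\ge2$, let $A\subseteq G\times G$ have density $\alpha>0$, and put $\mathcal L=\log(3/\alpha)$. Then, for an absolute constant $C$,
\[\Pr_{x,y,d\in G}\bigl[(x,y),(x+d,y),(x,y+d)\in A\bigr]\ge\exp\bigl(-C\mathcal L^{12}\min\{\mathcal L^3\log(2\mathcal L),\log r\}\bigr).\]
\end{theorem}

\begin{proof}
Put $\ell=10^4k$. The functions $1+a$ and $1+b$ are at most $e^{4pL}\le e^{\ell P/S}$. Since $\eps$ is small, Lemma~\ref{lem:hyp} shows that Theorem~\ref{thm:sift} applies to both $a$ and $b$. Consequently the families $v_x=a_x/\sigma'$ $(x\in X_0)$ and $w_y=b_y/\sigma'$ $(y\in Y_0)$ satisfy the hypothesis of Lemma~\ref{lem:spec} with $\gamma=1/100$. Take $u$ from Lemma~\ref{lem:common}, and let
\[X'=\{x\in X_0:\ip{v_x}u\ge0.99\},\qquad Y'=\{y\in Y_0:\ip{w_y}u\ge0.99\}.\]
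Write $\tau=|X'|/|X_0|$. Lemmas~\ref{lem:hyp} and~\ref{lem:common} give
\[1-O(\sqrt\eps)\le\E_{x\in X_0}\ip{v_x}u\le\tau^{1-1/p}+0.99(1-\tau).\]
Since $\tau^{1-1/p}\le\tau+1/p$, we get $\tau=1-O(\sqrt\eps)$. The same holds for $Y'$.

By Lemma~\ref{lem:upper}, the rectangles $(X_0\setminus X')\times Y_0$ and $X'\times(Y_0\setminus Y')$ each have energy $O(\sqrt\eps)\sigma^2\bar n|B_1|$. Subadditivity and (b) therefore give
\[|A\cap(X'\times Y')|\ge\cE(X'\times Y')\ge(1-O(\sqrt\eps))\sigma^2\bar n|B_1|\ge\tfrac12\sigma^2|X_0||Y_0|.\]
By Lemma~\ref{lem:spec}, at most $3^{-k}|X_0||Y_0|$ pairs in $X'\times Y'$ have $\ip{a_x}{b_y}<\sigma^2/2$. So at least $\frac14\sigma^2|X_0||Y_0|$ points $(x,y)\in A$ have $\ip{a_x}{b_y}\ge\sigma^2/2$. For each of them, at least $\frac12\sigma^2\delta_X\delta_Y|Z|$ values of $z$ satisfy $(x,z-x),(z-y,y)\in A$. Setting $d=z-x-y$, we obtain at least
\[\tfrac1{16}\sigma^4\delta_X^2\delta_Y^2|B_2|^3\ge\exp(-O_\eps(L^3))|B_2|^3\]
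triples $(x,y,d)$ of the required kind.

By \eqref{eq:params}, $B_2$ has rank $O_\eps(L^{12})$ and radius at least $\exp(-O_\eps(L^3\log L))$. So \eqref{eq:size} gives $|B_2|\ge\exp(-O_\eps(L^{15}\log L))|G|$. Also $B_2$ contains the common kernel of the characters in $\Gamma$, so $|B_2|\ge r^{-|\Gamma|}|G|$. Since $\eps$ is an absolute constant and $L\le L_0\mathcal L$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:ff}]
If $A$ is nonempty and corner-free, the probability in Theorem~\ref{thm:count} is at most $1/|G|$. Hence $\log|G|\le C\mathcal L^{15}\log(2\mathcal L)$. If $G=\mathbb F_q^n$, then $r\le q$ and so $n\le C\mathcal L^{12}$. These inequalities give the two theorems once $|G|$, respectively $n$, exceeds an absolute constant.

For the remaining cases it suffices to know that $\alpha\le5/6$ whenever $|G|\ge2$, and to decrease $c$. Indeed, for fixed $d\ne0$ and uniform $x,y$, a union bound shows that all three points lie in $A$ with probability at least $3\alpha-2$. So in fact $\alpha\le2/3$.
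\end{proof}

\appendix

\section{A Local Chang Lemma}\label{app:chang}

The proof uses Sanders's idea of dissociativity relative to a measure \cite{San12b}.

\begin{proof}[Proof of Lemma~\ref{lem:chang}]
By \eqref{eq:stable}, $B$ is $B(\Gamma,\eta\rho)$-stable. Let $\beta$ be the measure from Lemma~\ref{lem:smooth}, and let $\Sigma=\{\chi:|\E_\cT\chi|\ge1/2\}$. A \emph{Riesz product} on $\Lambda\subseteq\Sigma$ is a function
\[F=\prod_{\chi\in\Lambda}(1+\operatorname{Re}(\omega_\chi\chi)),\qquad|\omega_\chi|\le1/4.\]
Call $\Lambda$ \emph{free} if $\E_\beta F\le e^{|\Lambda|/32}$ for every such $F$. The empty set is free. Let $\Lambda$ be a maximal free set.

Choose each $\omega_\chi$ of modulus $1/4$ with $\E_\cT\omega_\chi\chi\ge1/8$. By Jensen's inequality and the bound $\log(1+s)\ge s-s^2$ for $|s|\le1/4$,
\[e^{|\Lambda|/16}\le\E_\cT F\le2e^H\E_\beta F\le2e^{H+|\Lambda|/32}.\]
Hence $|\Lambda|\le64H$. Let $B'$ be an admissible Bohr set with characters $\Gamma\cup\Lambda$ and radius in $[\eta\rho/2,\eta\rho]$, and let $t\in B'$. The conclusion is clear for $\chi\in\Lambda$.

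Let $\chi\in\Sigma\setminus\Lambda$. By maximality there are a Riesz product $F$ on $\Lambda$ and a number $\omega$ with $|\omega|\le1/4$ such that
\[\E_\beta F\,(1+\operatorname{Re}(\omega\chi))>e^{(|\Lambda|+1)/32}\ge e^{1/32}\E_\beta F.\]
So $|\E_\beta F\chi|\ge\frac18\E_\beta F$. Translation by $t$ changes $\beta F$ pointwise by a factor $\exp(O(\theta+D\eta))=1+O(\theta)$. Therefore $|\chi(t)-1|\,|\E_\beta F\chi|\le O(\theta)\E_\beta F$, and the lemma follows.
\end{proof}

\end{document}
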